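\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Ricci flows originating at sub-Riemannian structures]{The Ricci flows originating at sub-Riemannian structures and at Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Ricci flows on closed manifolds whose backward limit is sub-Riemannian, with no symmetry assumption. In dimension three, a non-integrable plane field with a metric is such a limit if and only if it is contact, and it then determines the flow up to scaling and time translation. In every dimension, we classify the flows originating at a structure of step two. We also construct a Ricci flow from every volume-preserving Anosov flow on a closed three-manifold. These results extend to non-homogeneous manifolds both the generic and the exceptional behavior found on $\mathrm{SL}(2,\mathbb R)$ by Cao, Guckenheimer and Saloff-Coste.
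\end{abstract}

\section{Introduction}

\subsection{Backward limits of the Ricci flow}
Let $M$ be a closed connected manifold of dimension $n$. Hamilton \cite{Ha} proved that every smooth metric on $M$ is the initial value of a unique solution of the Ricci flow
\begin{equation}\label{RF}
\partial_t g=-2Rc .
\end{equation}
For a locally homogeneous metric, \eqref{RF} is an ODE system and can be solved in both time directions. In dimension three, the forward direction was treated by Isenberg and Jackson \cite{IJ}. The backward direction was treated by Cao and Saloff-Coste \cite{CS}, and completed for $\mathrm{SL}(2,\mathbb R)$ by Cao, Guckenheimer and Saloff-Coste \cite{CGS}. They found that, on a non-abelian unimodular group, a generic solution has a finite backward existence time and converges there, after rescaling, to a sub-Riemannian geometry of Heisenberg type. Bell \cite{Be} obtained related results in dimension four.

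Without homogeneity the backward equation is ill-posed, and the question must be turned around. Which sub-Riemannian structures are backward limits of Ricci flows, and do they determine the flow? Work on Ricci flow from singular spaces typically uses lower curvature bounds, closeness to a Riemannian metric, or conical models; see the survey \cite{Si}. None of these is available here. Erbar and Juillet \cite{EJ} showed that a different evolution, which is only tangent to the Ricci flow, smooths the Heisenberg group. For \eqref{RF} itself, we know of no earlier result beyond solutions that reduce to ODEs.

By a \emph{sub-Riemannian structure} we mean a smooth subbundle $H\subset TM$ of rank $0<p<n$ with a smooth metric $\gamma$. Its cometric $\gamma^{-1}$ is a degenerate quadratic form on $T^*M$. Let $g(t)$, $t\in(t_0,T)$, be a solution of \eqref{RF}, where $t_0\ge-\infty$ and $T$ is maximal. Following the homogeneous case \cite{CS}, we say that $g$ \emph{originates at} $(H,\gamma)$ if, for some function $r(t)>0$,
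\begin{equation}\label{orig}
\big(r(t)^2g(t)\big)^{-1}\longrightarrow\gamma^{-1}\quad\text{in }C^\infty\text{ as }t\downarrow t_0 .
\end{equation}
No curvature bound and no rate are assumed. Two solutions are \emph{equivalent} if they differ by a time translation and a rescaling $g\mapsto\lambda g(\cdot/\lambda)$.

If $H$ is a contact plane field on a $3$-manifold, let $\theta$ be the contact form, defined up to sign, for which $d\theta|_H$ is the area form of $\gamma$. Extend $\gamma$ by zero on the Reeb direction.

\begin{theorem}\label{T1}
Let $n=3$ and let $(H,\gamma)$ be a sub-Riemannian structure whose plane field $H$ is not integrable.
\begin{enumerate}
\item A Ricci flow originates at $(H,\gamma)$ if and only if $H$ is contact at every point.
\item In that case the flow is unique up to equivalence, and $t_0$ is finite. Normalized suitably, with $t_0=0$, it satisfies $|Rm|=O(1/t)$ and
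\[
g(t)=\big(1+O(t^{1/3})\big)\big(t^{1/3}\gamma+\tfrac13t^{-1/3}\theta^2\big)\quad\text{as }t\to0 .
\]
The distances $t^{-1/6}d_{g(t)}$ converge uniformly to the Carnot--Carath\'eodory distance of $(H,\gamma)$.
\item Let $g_\varepsilon$ be the Ricci flow with $g_\varepsilon(0)=\gamma+\varepsilon^{-2}\theta^2$, and let $\lambda=\varepsilon/\sqrt3$. As $\varepsilon\to0$, $\lambda g_\varepsilon(t/\lambda)\to g(t)$ smoothly on compact subsets of $M\times(0,T)$.
\end{enumerate}
\end{theorem}

Thus the Heisenberg type seen in \cite{CS,CGS} is forced by the equation, and every structure of that type occurs. By Martinet's theorem \cite{Ma}, such structures exist on every closed orientable $3$-manifold. By (3), the flow $g_\varepsilon$ lives for a time at least $c/\varepsilon$, although its initial curvature is of order $\varepsilon^{-2}$.

\subsection{Sub-Riemannian structures in higher dimensions}
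For $\xi$ in the annihilator $H^\perp\subset T^*M$, define a skew endomorphism $J_\xi$ of $H$ by $\gamma(J_\xi X,X')=\xi([X,X'])$. Call a smooth subbundle $W\subset H^\perp$ of rank $l\ge1$ \emph{balanced} if $-\tr J_\xi^2$ is positive definite on $W$ and, for an orthonormal basis $\xi_1,\dots,\xi_l$ of this form,
\[
J_{\xi_1}^2+\dots+J_{\xi_l}^2=-\frac lp\,I .
\]
Let $H_W\supset H$ be the annihilator of $W$, and set
\begin{equation}\label{nub}
\nu=\frac{2l}{p+4l},\qquad b=\frac{2p}{p+4l}=2-4\nu .
\end{equation}

\begin{theorem}\label{T2}
Let $(H,\gamma)$ be a sub-Riemannian structure on $M$.
\begin{enumerate}
\item Each pair $(W,k_0)$, where $W$ is balanced and $k_0$ is a smooth metric on $H_W/H$, determines a Ricci flow originating at $(H,\gamma)$, with $t_0=0$, $r^2=t^{-\nu}$ and $|Rm|=O(1/t)$.
\item If $H+[H,H]=TM$, every Ricci flow originating at $(H,\gamma)$ is equivalent to the flow of exactly one such pair.
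\end{enumerate}
\end{theorem}

For example, a contact structure of any dimension with a metric $\gamma$ is a backward limit if and only if the $J_\xi^2$ are scalar, and the flow is then unique. If the bracket $\Lambda^2H\to TM/H$ is injective and $p\ge2$, as for Engel and $(2,3,5)$ distributions, every metric $\gamma$ occurs. Indeed, any $W$ mapping isomorphically onto $\mathfrak{so}(H)$ is balanced. Part (1) is a case of Theorem \ref{T4}, which allows nilsoliton models of any step. We do not classify the flows originating at structures of higher step when $n\ge4$.

\subsection{The exceptional solutions on $\mathrm{SL}(2,\mathbb R)$}
On the exceptional hypersurface of \cite{CGS} there is no sub-Riemannian limit. Once the volume normalization is undone, two coefficients of the metric converge and the third vanishes linearly. On a compact quotient, the shrinking direction generates an Anosov flow. This behavior also persists without homogeneity.

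\begin{theorem}\label{T3}
Let $X$ be a smooth volume-preserving Anosov vector field on a closed $3$-manifold $M$. There are continuous $1$-forms $\alpha$ and $\eta_\pm$, the last two defined up to sign, with the following properties. We have $\alpha(X)>0$, and $\ker\eta_+$, $\ker\eta_-$ are the weak stable and weak unstable planes. For every $\beta<1$ there are a smooth Ricci flow $g(t)$, $t\in(0,T)$, with $|Rm|=O(1/t)$, and a $C^1$ diffeomorphism $\psi$ of $M$ such that
\[
\psi^*g(t)=\big(1+O(t^\beta)\big)\big(4t\,\alpha^2+\eta_+^2+\eta_-^2\big)\quad\text{as }t\to0 .
\]
\end{theorem}

We make no uniqueness claim in this case. The local models in Theorems \ref{T1} and \ref{T3} are the Nil and Sol expanding solitons, familiar from the long-time behavior of the flow \cite{Lo}.

\subsection{Normalizations}
The $C^j$ norms refer to a fixed background metric. We write $f=\cO(t^\beta)$ if $\|f\|_{C^j}=O(t^\beta)$ for every $j$. We write $f\le t^{\beta+o(1)}$ if $f=O(t^{\beta-\epsilon})$ for every $\epsilon>0$. The usual interpolation inequalities give the following, also locally on open sets:
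\begin{equation}\label{I}
\|f\|_{C^0}\le t^{\beta+o(1)}\ \text{ and }\ f=\cO(t^{-N})\ \Longrightarrow\ \|f\|_{C^j}\le t^{\beta+o(1)}\ \text{ for all }j .
\end{equation}
Here $N$ is any fixed number. If $f(t)$ converges uniformly at a positive power rate and $f=\cO(t^{-N})$, then applying \eqref{I} to $f(t)-f(s)$, $t/2\le s\le t$, shows that it converges in $C^\infty$.

\section{The Ricci flow on filtered manifolds}

\subsection{The rescaled system}
Fix a splitting $TM=\bigoplus_dE_d$ into smooth subbundles, indexed by finitely many real weights $d>0$, such that
\[
[E_d,E_{d'}]\subset\bigoplus_{d''\le d+d'}E_{d''} .
\]
Let $D=d$ on $E_d$, and $\Lambda=D-\frac12I$. For sections $X$ of $E_d$ and $X'$ of $E_{d'}$, let $\mu(X,X')$ be the component of $[X,X']$ of weight $d+d'$. Then $\mu$ is a tensor. It makes each $T_xM$ a nilpotent Lie algebra with derivation $D$. For an inner product $G$ on $T_xM$, let $Rc_\mu(G)$ and $\Ric_\mu(G)$ be the Ricci tensor and Ricci operator of the corresponding left-invariant metric.

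To a family of metrics $g(t)$ we associate
\[
G(t)=g(t)(t^\Lambda\,\cdot\,,t^\Lambda\,\cdot\,).
\]
If $X_i\in E_{d_i}$ is a local frame, the $G(X_i,X_j)$ are the coefficients of $t^{-1}g$ in the frame $t^{d_i}X_i$. Let $\sigma>0$ be the smallest of the weights and of the positive numbers $d+d'-d''$. The structure functions of the frame $t^{d_i}X_i$ are those of $\mu$ up to $\cO(t^\sigma)$, and each derivative along this frame gains a factor $t^\sigma$. Hence \eqref{RF} becomes
\begin{equation}\label{sys}
\begin{gathered}
t\partial_tG=\Phi(G)+t^\sigma\mathcal E(G),\\
\Phi(G)=G(\Lambda\cdot,\cdot)+G(\cdot,\Lambda\cdot)-2Rc_\mu(G).
\end{gathered}
\end{equation}
Here $\mathcal E$ is a polynomial in $G$, $G^{-1}$ and the first two derivatives of $G$, with coefficients that are $\cO(1)$. For the same reason, if $G^{\pm1}=\cO(1)$ then $|\nabla^jRm|=O(t^{-1-j/2})$ for all $j$.

\subsection{Asymptotic results}
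Let $k$ be a metric on $M$ for which the $E_d$ are orthogonal. The equation $\Phi(k)=0$ reads
\begin{equation}\label{sol}
\Ric_\mu(k)=D-\tfrac12I ,
\end{equation}
which is Lauret's nilsoliton equation \cite{La1}. The isomorphism type of $\mu$ may vary from point to point.

\begin{theorem}\label{T4}
There is a Ricci flow on an interval $(0,T)$ with $G(t)\to k$ in $C^\infty$ as $t\to0$ if and only if \eqref{sol} holds at every point. This flow is unique, and $G-k=\cO(t^\sigma)$. It is the limit as $\delta\to0$, smoothly on compact subsets of $M\times(0,T)$, of the Ricci flows $g_\delta$ defined for $t\ge\delta$ by $G_\delta(\delta)=k$.
\end{theorem}

The existence proof follows a scheme used for Kasner-like singularities in general relativity \cite{AR,FL}: one solves ODEs to high order and then corrects the error.

\begin{rema}\label{split}
The flow depends only on the filtration $\bigoplus_{d'\le d}E_{d'}$ and on the metrics that $k$ induces on its successive quotients. Indeed, the natural isomorphism $L$ between two splittings is the identity plus a weight-lowering map, so $t^{-D}Lt^D\to I$.
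\end{rema}

\begin{proof}[Proof of Theorem \ref{T2}(1)]
Write $H_W=H\oplus V_0$ and $TM=H_W\oplus V_1$. Give $H$, $V_0$, $V_1$ the weights
\begin{equation}\label{wts}
\tfrac12(1-\nu)\ <\ \tfrac12\ <\ 1-\nu .
\end{equation}
The bracket condition holds because every sum of two weights is at least $1-\nu$. The only non-zero part of $\mu$ is $\Lambda^2H\to V_1$. Put
\begin{equation}\label{k}
k=\gamma\oplus k_0\oplus b\,(\xi_1^2+\dots+\xi_l^2).
\end{equation}
For a nilpotent Lie algebra with orthonormal basis $e_i$,
\begin{equation}\label{nil}
Rc_\mu(X,X)=-\tfrac12\sum_i|\mu(X,e_i)|^2+\tfrac14\sum_{i,j}\langle\mu(e_i,e_j),X\rangle^2 .
\end{equation}
So $\Ric_\mu(k)$ equals $\frac b2\sum J_{\xi_i}^2=-\nu/2$ on $H$, $0$ on $V_0$, and $b/4=\frac12-\nu$ on $V_1$. This is \eqref{sol}. The flow of Theorem \ref{T4} satisfies $t^\nu g^{-1}\to\gamma^{-1}$ in $C^\infty$. By Remark \ref{split}, it does not depend on the choice of $V_0$ and $V_1$.
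\end{proof}

\subsection{The ODE system at a point}
On the inner products of $T_xM$ we use the complete distance $\dist(G,k)=|\log(k^{-1}G)|$. The next lemma expresses the known convexity of $|\mu|_G^2$ in $G$; compare \cite{He,La2}.

\begin{lemma}\label{L1}
Suppose that $k$ makes the $E_d$ orthogonal and satisfies \eqref{sol} at $x$.
\begin{enumerate}
\item $\mathcal A=-\Phi'(k)$ is symmetric and non-negative.
\item If $t\partial_tG=\Phi(G)+\mathcal F$, then $t\partial_t\dist(G,k)\le|\mathcal F|_G$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Use $k$ to identify bilinear forms with endomorphisms. Set $\pi(B)\mu=B\mu-\mu(B\cdot,\cdot)-\mu(\cdot,B\cdot)$. The operator $\pi(B)$ is symmetric when $B$ is. Formula \eqref{nil} is equivalent to $\tr(\Ric_\mu(G)B)=\frac14\langle\pi(B)\mu,\mu\rangle_G$ for all $B$; see \cite{La2}. For $G=e^L$ with $L$ symmetric, this gives
\[
\tr(\Ric_\mu(G)B)=\tfrac14\langle e^{\pi(L)}\pi(B)\mu,\mu\rangle_k .
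\]
We have $\Phi(G)=\Lambda G+G\Lambda-2G\Ric_\mu(G)$ and $\Ric_\mu(k)=\Lambda$. Differentiating at $L=0$, and using that $[\Lambda,L]$ is skew, we get
\[
\langle\mathcal AL,B\rangle=\tfrac12\langle\pi(L)\mu,\pi(B)\mu\rangle
\]
for symmetric $L,B$. This proves (1). For (2), note that $\partial_t\frac12|L|^2=\tr(LG^{-1}\partial_tG)$ and
\[
\tr(LG^{-1}\Phi(G))=-\tfrac12\big\langle\pi(L)(e^{\pi(L)}-1)\mu,\mu\big\rangle\le0 .\qedhere
\]
\end{proof}

Assume \eqref{sol} on $M$ and put $G=k+z$. Then \eqref{sys} reads
\[
t\partial_tz+\mathcal Az=\mathcal N(z),\qquad \mathcal N(z)=\Phi(k+z)+\mathcal Az+t^\sigma\mathcal E(k+z).
\]
We have $\mathcal N(0)=\cO(t^\sigma)$. The first two terms of $\mathcal N$ together vanish to second order in $z$. So for small $t$,
\begin{equation}\label{lip}
z,z'=\cO(t^{\sigma/2}),\ \ z-z'=\cO(t^\beta)\ \Longrightarrow\ \mathcal N(z)-\mathcal N(z')=\cO(t^{\beta+\sigma/2}).
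\end{equation}
By Lemma \ref{L1}(1) and Duhamel's formula, $\|(s/t)^{\mathcal A}\|_{C^j}\le C_j(1+\log(t/s))^j$ for $s\le t$. Hence the operator
\[
\mathcal K_\delta f(t)=\int_\delta^t(s/t)^{\mathcal A}f(s)\,\frac{ds}s
\]
preserves $\cO(t^\beta)$ for each $\beta>0$, uniformly in $\delta\ge0$.

Define $z_0=0$ and $z_{i+1}=\mathcal K_\delta\mathcal N(z_i)$. By \eqref{lip} and induction, $z_i$ is defined from time $\delta$ up to a time independent of $\delta$, and
\begin{equation}\label{app}
z_i(\delta)=0,\qquad z_i=\cO(t^\sigma),\qquad t\partial_tz_i+\mathcal Az_i-\mathcal N(z_i)=\cO(t^{\sigma+i\sigma/2}).
\end{equation}
The constants are independent of $\delta$.

\subsection{From approximate to exact solutions}
Let $\tilde g(t)$, $t\in[\delta,T_0]$, $T_0\le1$, be a family of metrics, and put $\Psi=\partial_t\tilde g+2\widetilde{Rc}$. In this subsection, norms and $\nabla$ refer to $\tilde g$. Assume that for some $\beta>0$ and all $j$,
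\begin{equation}\label{hyp}
|\nabla^j\widetilde{Rm}|\le C_jt^{-1-j/2},\qquad|\nabla^j\Psi|\le C_jt^{\beta-1-j/2}.
\end{equation}
Let $\hat g=\tilde g+h$ solve the Ricci--DeTurck equation \cite{DT}
\[
\partial_t\hat g=-2Rc(\hat g)+\mathcal L_Y\hat g,\qquad Y^m=\hat g^{ij}(\hat\Gamma_{ij}^m-\tilde\Gamma_{ij}^m),\qquad h(\delta)=0 .
\]
Write $(\mathring Rh)_{ij}=\tilde R_{imjq}h^{mq}$, with the sign for which $\mathring R\tilde g=\widetilde{Rc}$.

\begin{lemma}\label{L2}
Suppose that $2t\langle\mathring Rh,h\rangle\le\beta_0|h|^2$ for all symmetric $h$, where $\beta_0<\beta$. Then there are $T>0$ and constants $C_j'$, depending only on $n,T_0,\beta,\beta_0$ and the $C_j$, such that for $\delta<T$ the solution exists on $[\delta,T]$ and $|\nabla^jh|\le C'_jt^{\beta-j/2}$.
\end{lemma}

\begin{proof}
Let $D_t$ be the time derivative compatible with $\tilde g(t)$, and let $\Box=D_t-\hat g^{ij}\nabla_i\nabla_j$. Shi's form of the equation \cite[Lemma 2.1]{Sh} gives
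\begin{equation}\label{box}
\Box h=2\mathring Rh-\Psi+\nabla h*\nabla h+\widetilde{Rm}*h*h+\Psi*h .
\end{equation}
Here $*$ denotes contractions with coefficients depending smoothly on $h$. Work on the largest interval in $[\delta,T]$ on which
\begin{equation}\label{boot}
|h|+t^{1/2}|\nabla h|+t|\nabla^2h|\le t^{\beta/2}.
\end{equation}
Fix $\beta_1\in(\beta_0,\beta)$. If $T$ is small, then
\[
\Box|h|^2\le-|\nabla h|^2+2\beta_1t^{-1}|h|^2+Ct^{\beta-1}|h| ,
\]
and the maximum principle gives
\begin{equation}\label{C0}
|h|\le Ct^\beta .
\end{equation}

The rest of the proof uses only \eqref{hyp}, \eqref{boot} and \eqref{C0}. Let $p_j=t^j|\nabla^jh|^2$, and suppose that $p_i\le Ct^{2\beta}$ for $i<j$. Differentiate \eqref{box} $j$ times. In the resulting lower order terms, $\nabla^{j+1}h$ and $\nabla^jh$ are multiplied only by factors controlled by \eqref{hyp} and \eqref{boot}. Hence
\[
t\Box p_j\le-p_{j+1}+Cp_j+Ct^{2\beta},\qquad t\Box p_{j-1}\le-p_j+Ct^{2\beta}.
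\]
The maximum principle applied to $p_j+Cp_{j-1}$ gives $p_j\le Ct^{2\beta}$. The cases $j\le2$ improve \eqref{boot} when $T$ is small. The bounds for all $j$ then allow the solution to be continued up to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
If $G\to k$ in $C^\infty$, then $t\partial_tG\to\Phi(k)$ by \eqref{sys}, which forces $\Phi(k)=0$. From now on we assume \eqref{sol}.

\emph{Existence.} Let $\tilde g$ correspond to $k+z_i$. By \eqref{app}, it satisfies \eqref{hyp} with $\beta=\sigma+i\sigma/2$. On a short enough interval $\|z_i\|_{C^2}\le1/2$, so $\beta_0$ can be chosen independently of $i$. Thus Lemma \ref{L2} applies for all large $i$.

In the background norms we get $\|h\|_{C^j}+\|Y\|_{C^j}\le Ct^{\beta-N_j}$, where $N_j$ depends only on $j$ and the weights. Let $\phi_t$ be the flow of $-Y$ with $\phi_\delta=\mathrm{id}$. Then $g_\delta=\phi_t^*\hat g$. For $\beta>N_j$, the map $\phi_t$ is within $Ct^{\beta-N_j}$ of the identity in $C^j$.

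The flow $g_\delta$ does not depend on $i$, so we may take $i$ large in terms of $j$. We obtain $T_j>0$ and $C_j$, independent of $\delta$, such that $g_\delta$ exists on $[\delta,T_j]$ and
\[
\|G_\delta-k\|_{C^j}\le C_jt^\sigma\quad\text{on }[\delta,T_j].
\]
In particular $|Rm|\le C/t$ on $[\delta,T_2]$. For $\delta<T_j/2$, Shi's derivative estimates \cite{Sh} extend the $C^j$ bound from time $T_j$ to time $T_2$. By the Arzel\`a--Ascoli theorem, every sequence $\delta\to0$ has a subsequence along which $g_\delta$ converges to a Ricci flow on $(0,T_2]$ with $G-k=\cO(t^\sigma)$.

\emph{Uniqueness.} Let $g,g'$ be two flows with $G=k+z$ and $G'=k+z'$ tending to $k$ in $C^\infty$. Lemma \ref{L1}(2) gives $|z|\le Ct^\sigma$, so $z=\cO(t^{\sigma/2})$ by \eqref{I}. Duhamel's formula gives $z=\mathcal K_0\mathcal N(z)$. The same holds for $z'$. Iterating \eqref{lip}, we find $z-z'=\cO(t^N)$ for every $N$.

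Put $h=g-g'$, $A=\nabla-\nabla'$ and $S=Rm-Rm'$. The two metrics are uniformly equivalent, with curvature $O(t^{-1})$ and curvature derivative $O(t^{-3/2})$. Kotschwar's inequalities \cite[Section 1.1]{Ko} therefore take the form
\begin{gather*}
|\partial_th|\le C|S|,\qquad|\partial_tA|\le C(t^{-3/2}|h|+t^{-1}|A|+|\nabla S|),\\
|\partial_tS-\Delta S-\dv\mathcal U|\le C(t^{-2}|h|+t^{-3/2}|A|+t^{-1}|S|),
\end{gather*}
where $|\mathcal U|\le C(t^{-3/2}|h|+t^{-1}|A|)$. After an integration by parts, the energy
\[
\mathcal I=\int_M\big(|h|^2+t|A|^2+t^2|S|^2\big)\,d\mathrm{vol}_g
\]
satisfies $\mathcal I'\le C\mathcal I/t$. It vanishes to infinite order at $t=0$, so it is zero, and $g=g'$.

Uniqueness shows that the whole family $g_\delta$ converges on $(0,T_2]$. Continuous dependence on initial data extends the convergence to the maximal interval.
\end{proof}

\section{The Ricci flows originating at a sub-Riemannian structure}

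\subsection{The ODE system}
Let $g$ originate at $(H,\gamma)$. Fix a complement $V$ of $H$, and let $H_t$ be the $g(t)$-orthogonal complement of $V$. Let $B=g|_V$, and let $Q$ be the restriction of $g^{-1}$ to the annihilator of $V$. Then \eqref{orig} says that locally
\[
(r^2g)^{-1}=\sum_{i=1}^pe_i\otimes e_i+w,\qquad w=r^{-2}B^{-1},
\]
where $w\to0$ in $C^\infty$, and $e_i$ is a frame of $H_t$ converging in $C^\infty$ to a $\gamma$-orthonormal frame of $H$. Put $a=(\det Q/\det\gamma^{-1})^{1/p}$, so that $a/r^2\to1$.

Let $U$ be the open set on which $H+[H,H]=TM$, and assume $U\ne\emptyset$. In this subsection and the next, estimates are locally uniform on $U$. There, $-\tr J_\xi^2$ is a metric on $H^\perp=V^*$, and so defines a metric on $V$. Let $\lambda_1\ge\dots\ge\lambda_{n-p}$ be the eigenvalues of $B$ with respect to it, and set $\kappa_i=a^2\lambda_i$.

\begin{lemma}\label{L3}
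Consider the two-step Lie algebra $H_t\oplus V$ in which $V$ is central and the bracket of $H_t$ is the $V$-component of the Lie bracket. Up to an error of $g$-norm $o(\kappa_1)$, the Ricci operator of $g(t)$ is that of this algebra.
\end{lemma}

\begin{proof}
Work with the metric $r^2g$, and put $u^2=r^2\lambda_1$. Then $u\to\infty$ and $r^2u^2\sim\kappa_1$. Fix $(x,t)$. Choose constant linear combinations $Z_m$ of a fixed local frame of $V$ that are orthonormal at $(x,t)$. Their $C^j$ norms are $o(1)$, and those of the dual frame are $O(u)$.

If $\zeta$ is a constant unit combination of this dual frame, then $f=w(\zeta,\zeta)$ satisfies $f\ge0$, $f(x)=1$ and $\|f\|_{C^2}=o(u^2)$. Glaeser's inequality $|df|^2\le Cf\|f\|_{C^2}$ for non-negative functions \cite{Gl} gives $|df(x)|=o(u)$. By polarization and inversion, the metric coefficients in the frame $(e_i,Z_m)$ have first derivatives $o(u)$ and second derivatives $o(u^2)$ at $x$.

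The structure functions of this frame, and their derivatives, are $O(u)$. The structure functions are $o(u)$, except for the $V$-components of $[e_i,e_j]$. So every term of the Ricci tensor is $o(u^2)$, except the products of two of these components. Those products make up the Ricci tensor of the algebra.
\end{proof}

The $\lambda_i$ are locally Lipschitz in $t$. By Lemma \ref{L3} and \eqref{nil}, for almost every $t$,
\begin{equation}\label{ode1}
\partial_t\log a=-\frac1p\sum_j\kappa_j+o(\kappa_1),\qquad\partial_t\log\lambda_i=-\frac12\kappa_i+o(\kappa_1).
\end{equation}
In terms of the ratios $y_i=\kappa_i/\kappa_1\in(0,1]$, this gives
\begin{equation}\label{ode2}
\partial_t\frac1{\kappa_1}=\frac12+\frac2p\sum_jy_j+o(1),\qquad\partial_t\log y_i=\kappa_1\Big(\frac{1-y_i}2+o(1)\Big).
\end{equation}

\subsection{Asymptotic results}
\begin{prop}\label{P}
The time $t_0$ is finite. After replacing $g$ by an equivalent solution, $t_0=0$, and there are a balanced bundle $W$ over $U$ and a metric $k_0$ on $H_W/H$ with the following property. For a splitting with the weights \eqref{wts}, $G(t)$ converges in $C^\infty_{\rm loc}(U)$ to the metric \eqref{k}. Moreover, \eqref{orig} holds with $r^2=t^{-\nu}$.
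\end{prop}

\begin{proof}
\emph{Step 1: the eigenvalues.} Near $t_0$, the derivative of the positive function $1/\kappa_1$ lies between two positive constants. So $t_0$ is finite, and we set $t_0=0$. If $1/\kappa_1$ had a positive limit at some point, the Ricci curvature would be bounded there. Then $g(t)$ would converge to an inner product at that point, contradicting \eqref{orig}. Hence $c/t\le\kappa_1\le C/t$.

Given $\epsilon>0$, \eqref{ode2} provides $t_\epsilon>0$ with the following property. If $y_i(x,t)<1-\epsilon$ and $t\le t_\epsilon$, then $y_i(x,s)\le(s/t)^{c\epsilon/4}y_i(x,t)$ for all $s\le t$. So each $y_i(x,\cdot)$ tends to $0$ or to $1$. If $l$ of them tend to $1$, then \eqref{ode1} and \eqref{ode2} give, with the notation \eqref{nub},
\[
t\kappa_1\to b,\qquad r^2=t^{-\nu+o(1)} .
\]
As $r$ does not depend on $x$, neither does $l$. The property of $t_\epsilon$ and compactness now show that the convergence of the $y_i$ is locally uniform. By \eqref{ode1},
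\[
\lambda_i=t^{-b/2+o(1)}\quad(i\le l),\qquad\lambda_i=t^{o(1)}\quad(i>l).
\]

\emph{Step 2: the bundle $W$.} Let $\Pi_t$ be the spectral projection of $B$ for $\lambda_1,\dots,\lambda_l$. We show that it converges smoothly, which is trivial if $l=n-p$. In an orthonormal eigenbasis, $|\partial_tB_{ij}|\le Ct^{-1}\sqrt{\lambda_i\lambda_j}$. Dividing by $\lambda_i-\lambda_j$ for $i\le l<j$ gives $|\partial_t\Pi_t|\le t^{b/4-1+o(1)}$. So $\Pi_t$ has a limit $\Pi$, and
\begin{equation}\label{Pi}
|\Pi_t-\Pi|\le t^{b/4+o(1)} .
\end{equation}
By \eqref{I}, all $C^j$ norms of $B^{-1}=r^2w$ are at most $t^{o(1)}$. The relevant spectral gap of $B^{-1}$ is $t^{o(1)}$, so the same bounds hold for $\Pi_t$. Hence $\Pi$ is smooth.

Put $V_0=\ker\Pi$ and $V_1=\operatorname{im}\Pi$, and let $W$ be the annihilator of $H\oplus V_0$. By Lemma \ref{L3}, the $H_t$-block of $t\Ric$ tends to $\frac b2\sum_{i\le l}J_{\xi_i}^2$, where $\xi_i$ is an orthonormal basis of $W$. Therefore $t\partial_t(Q/a)$ tends to $b$ times the trace-free part of $\sum J_{\xi_i}^2$. Since $Q/a$ converges, this trace-free part vanishes. So $W$ is balanced. Define $G$ using the splitting $H\oplus V_0\oplus V_1$ and the weights \eqref{wts}.

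\emph{Step 3: rough bounds for $G$.} On $V_1$ we have $g\le\lambda_1=t^{2\nu-1+o(1)}$. On $V_0$ we have $g\le t^{o(1)}$, by \eqref{Pi}. The $g(t)$-orthogonal projection $P_t$ onto any fixed subspace satisfies
\begin{equation}\label{proj}
g\big((\partial_tP_t)X,Z\big)=-2Rc(X-P_tX,Z)\quad\text{for $Z$ in that subspace.}
\end{equation}
Take the subspace $V$ and a fixed $X\in H$. Then $P_tX\to0$ and $|X-P_tX|_g=t^{\nu/2+o(1)}$, so $|\partial_tP_tX|_g\le t^{\nu/2-1+o(1)}$. Also $Rc\ge-o(1/t)g$ on $V$. Thus, for any $\epsilon>0$, $B(t)\le(t/s)^\epsilon B(s)$ for small $s<t$. Integrating from $0$ gives $|P_tX|_{g(t)}\le t^{\nu/2+o(1)}$.

These three bounds say that $G\le t^{o(1)}$. Since $\det g=\det B/\det Q$, Step 1 gives $\det G=t^{o(1)}$. So $G^{-1}\le t^{o(1)}$ as well. By \eqref{orig}, $G^{-1}=\cO(t^{-N})$ for some $N$. By \eqref{I}, all $C^j$ norms of $G^{\pm1}$ are at most $t^{o(1)}$. Thus \eqref{sys} becomes
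\begin{equation}\label{pert}
t\partial_tG=\Phi(G)+\mathcal F,\qquad|\mathcal F|_G=O(t^{\sigma/2}).
\end{equation}

\emph{Step 4: orthogonality.} By \eqref{nil}, $\Ric_\mu(G)$ maps $V$ into $V_1$, for every $G$. So it preserves both $V$ and $V_1$. Let $P_t$ be the orthogonal projection onto one of these two subspaces. By \eqref{proj} and \eqref{pert}, $|\partial_tP_t|_g=O(t^{\sigma/2-1})$.

Let $X$ be a fixed vector in a summand of weight $d$ outside the subspace. A component of $P_tX$ has weight $d'>d$. By Step 3, its background norm is at most $t^{d'-d+o(1)}$, so it tends to zero. Its time derivative is at most $t^{d'-d+\sigma/2-1+o(1)}$. Integrating from $0$, we obtain $|P_tX|_g=o(|X|_g)$. Hence $H$, $V_0$ and $V_1$ are asymptotically orthogonal.

\emph{Step 5: convergence.} Put $c(s)=r(s)^{-2}s^{-\nu}$ and
\[
k_s=c(s)\gamma\ \oplus\ G(s)|_{V_0}\ \oplus\ c(s)^2b\,(\xi_1^2+\dots+\xi_l^2).
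\]
Each $k_s$ satisfies \eqref{sol}. Step 4, together with $B/\lambda_1\to\Pi$ and $sr^4\lambda_1\to b$, shows that $\dist(G(s),k_s)\to0$. By Lemma \ref{L1}(2) and \eqref{pert},
\[
\dist(G(t),k_s)\le\dist(G(s),k_s)+Ct^{\sigma/2}\qquad(s<t).
\]
So at each point $k_s$ has a limit point $k$ as $s\to0$, and $\dist(G(t),k)\le Ct^{\sigma/2}$. By \eqref{I}, $G\to k$ in $C^\infty_{\rm loc}(U)$. In particular $c(s)$ has a positive limit. The rescaling $g\mapsto\lambda g(\cdot/\lambda)$ multiplies this limit by $\lambda^{1-\nu}$, so we can make it equal to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(2)]
Apply Proposition \ref{P} with $U=M$, and then the uniqueness in Theorem \ref{T4}. The time translation and the rescaling are uniquely determined. The normalized flow determines the pair: $H_W$ consists of the vectors whose $g(t)$-length stays bounded as $t\to0$, and $g(t)|_{H_W}$ converges to the pull-back of $k_0$.
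\end{proof}

\subsection{The two-dimensional heat equations in dimension three}
\begin{proof}[Proof of Theorem \ref{T1}]
If $H$ is contact, then $W=H^\perp$ is the only balanced bundle, and $H_W=H$. Here $\nu=\sigma=1/3$ and $b\,\xi_1^2=\theta^2/3$. So existence, uniqueness and the asymptotic formula follow from Theorems \ref{T2} and \ref{T4}. The distances of $\gamma+\varepsilon^{-2}\theta^2$ increase uniformly to the Carnot--Carath\'eodory distance as $\varepsilon\to0$ (see \cite{Gr}), which completes (2). For (3), observe that $\lambda g_\varepsilon(t/\lambda)=g_\delta(t+\delta)$ with $\delta=\lambda^3$.

It remains to prove that if $g$ originates at $(H,\gamma)$, then the non-empty contact set $U$ is all of $M$. Normalize $g$ as in Proposition \ref{P}, take $r^2=t^{-1/3}$, and use the time $\tau=\frac32t^{2/3}$. Then $d\tau=r^2dt$.

\emph{Step 1: linear equations.} Let $Z$ be a section of $V$, defined up to sign, of unit background length. Put $u=|Z|_{r^2g}$ and $e_0=Z/u$. We write $*$ for any function that is $\cO(1)$, and $\ell$ for any linear operator of order at most one with such coefficients. Note that $u^{-2}=\cO(1)$. Locally on $M$,
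\begin{align*}
[e_1,e_2]&=u\omega\,e_0+*e_1+*e_2,\\
[e_i,e_0]&=(-e_i\log u+*)\,e_0+u^{-1}(*e_1+*e_2).
\end{align*}
Here $\omega$ converges in $C^\infty$ to a function $\omega_0$, and $U=\{\omega_0\ne0\}$. We apply to the metric $r^2g$ the identity
\[
Rc(X,X)=\dv\nabla_XX-X(\dv X)-\tr(\nabla X\circ\nabla X).
\]
For $X=e_1$, the Koszul formula shows that $\nabla_XX$ is a vector field of size $\cO(1)$, and that
\[
\dv X=X\log u+*,\qquad\tr(\nabla X\circ\nabla X)=(X\log u)^2+\tfrac12u^2\omega^2+u^{-1}\ell u .
\]
For $X=e_0$ it gives $\nabla_XX=\sum(-e_i\log u+*)e_i$, $\dv X=*/u$, and a trace equal to $-\frac12u^2\omega^2+*$. Any vector field $X'=\cO(1)$ has $\dv X'=X'\log u+*$. Therefore
\begin{align*}
Rc(e_1,e_1)&=-\tfrac12u^2\omega^2-u^{-1}e_1^2u+u^{-1}\ell u,\\
Rc(e_0,e_0)&=\tfrac12u^2\omega^2-u^{-1}(e_1^2+e_2^2)u+u^{-1}\ell u .
\end{align*}
The first formula holds for any unit section $e_1$ of $H_t$ that is $\cO(1)$.

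Let $\xi$ be a fixed nowhere vanishing local $1$-form annihilating $V$. Let $e_\xi$ be the unit section of $H_t$ in the direction dual to $\xi$. The $\tau$-derivatives of $\log|Z|_g$, $\log|\xi|_g$ and $\log a$ are $-Rc(e_0,e_0)$, $Rc(e_\xi,e_\xi)$ and $Rc(e_1,e_1)+Rc(e_2,e_2)$. So the term $u^2\omega^2$ cancels in the evolution of
\[
v=|Z|_g/\sqrt a,\qquad v_\xi=|Z|_g/|\xi|_g .
\]
Each of these equals $u$ times a function of $t$ times a smoothly convergent factor with positive limit. We obtain the linear equations
\begin{equation}\label{heat}
\partial_\tau v=\tfrac32(e_1^2+e_2^2)v+\ell v,\qquad\partial_\tau v_\xi=(e_1^2+e_2^2+e_\xi^2)v_\xi+\ell v_\xi .
\end{equation}
Moreover $v_\xi/v\to1/|\xi|_\gamma$ uniformly. By Proposition \ref{P}, $v\to1/(\sqrt3\,|\omega_0|)$ on $U$.

The function $v$ is positive and globally defined. Integrating its equation against a partition of unity gives $|\frac d{d\tau}\int_Mv|\le C\int_Mv$ for the background measure. So $\int_Mv$ stays bounded as $\tau\to0$. By Fatou's lemma, $1/|\omega_0|$ is integrable on $U$.

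\emph{Step 2: blow-up at a zero of $\omega_0$.} Suppose $U\ne M$. Choose $x_0\notin U$ on the boundary of a small ball contained in $U$. Integrability forces $d\omega_0(x_0)=0$. Take coordinates centered at $x_0$ in which $\partial_3$ spans $V$, and $\partial_1,\partial_2$ is a $\gamma$-orthonormal basis of $H_{x_0}$. For $\rho\le\rho_0$, with $\rho_0$ small, put
\[
m(\rho)=\sup_{0<\tau\le\rho^2}\int_{|x|<\rho}v(x,\tau)\,dx .
\]
This function is bounded. Since $|\omega_0|\le C|x|^2$, Fatou's lemma gives $m(\rho)\ge c\rho$. Thus $m(\rho)\rho^{-3/2}\to\infty$ as $\rho\to0$. Choosing near-maximum points of this quotient on $[1/j,\rho_0]$, we find $\rho_j\to0$ such that
\[
m(R\rho_j)\le2R^{3/2}m(\rho_j)\quad\text{for }1\le R\le\rho_0/\rho_j .
\]
For $0<s\le1$, consider the measures $\rho_j^3\,m(\rho_j)^{-1}v(\rho_jx,\rho_j^2s)\,dx$. They give mass at most $2R^{3/2}$ to the ball of radius $R$. The supremum over $s$ of the mass of the unit ball is $1$. By \eqref{heat}, their integrals against a test function are uniformly Lipschitz in $s$. A subsequence therefore converges weakly, uniformly in $s$. The limit is a weakly continuous family of non-negative measures $\bar v(s)$ on $\mathbb R^3$, which is not identically zero and satisfies
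\begin{equation}\label{growth}
\bar v(s)(\{|x|<R\})\le2R^{3/2}\qquad(R\ge1).
\end{equation}

For $\xi=\cos\varphi\,dx_1+\sin\varphi\,dx_2$, the same rescalings of $v_\xi$ have the same limit. So both equations \eqref{heat} pass to the limit in the sense of distributions:
\[
\partial_s\bar v=\tfrac32(\partial_1^2+\partial_2^2)\bar v=\big(\partial_1^2+\partial_2^2+(\cos\varphi\,\partial_1+\sin\varphi\,\partial_2)^2\big)\bar v .
\]
This holds for all $\varphi$. Hence $(\partial_1^2-\partial_2^2)\bar v(s)=\partial_1\partial_2\bar v(s)=0$ for every $s$.

Integrate $\bar v(s)$ against a non-negative test function of $x_3$. The resulting measure on $\mathbb R^2$ has vanishing third derivatives, so it has a non-negative polynomial density. Unless it is zero, its mass in the disc of radius $R$ grows at least like $R^2$. So \eqref{growth} forces $\bar v\equiv0$. This contradiction shows that $U=M$.
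\end{proof}

\section{The Ricci flow originating at an Anosov flow}

\subsection{The model metric}
Let $X$ be as in Theorem \ref{T3}. We use the following theorem of Hurder and Katok \cite{HK}: the weak stable and weak unstable plane fields of a smooth volume-preserving Anosov flow on a closed $3$-manifold are of class $C^{1,\epsilon}$ for every $\epsilon<1$. We may assume $\beta>1/2$, and we write $\beta=(1+\epsilon)/2$.

Average a smooth metric on $TM/\mathbb RX$ over long orbit segments. This gives a smooth metric in which unstable vectors have lengths with positive derivative along the flow. Let $\eta_+$ vanish on the weak stable plane and have unit norm on the unstable line. Let $\eta_-$ vanish on the weak unstable plane, with $\eta_+\wedge\eta_-=\pm\iota_X\mathrm{vol}$. In a flow box with coordinates $(s,y)\in\mathbb R\times\mathbb R^2$ and $X=\partial_s$,
\[
\eta_\pm=e^{\pm f(s,y)}\zeta_\pm(y),\qquad\partial_sf>0 .
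\]
The $1$-forms $\zeta_\pm$ on the transversal, the function $f$, and all $s$-derivatives of $f$ are $C^{1,\epsilon}$. There is a unique $1$-form $\alpha'(y)$, of class $C^\epsilon$, with $d\zeta_\pm=\pm\alpha'\wedge\zeta_\pm$. The form $\alpha=df+\alpha'$ satisfies
\[
d\eta_\pm=\pm\alpha\wedge\eta_\pm .
\]
These equations determine $\alpha$, so it is globally defined.

Mollify $\alpha$ and $\eta_\pm$ in the variable $y$, at scale $\sqrt t$ and with an even kernel, in finitely many flow boxes. Patch the results with a partition of unity to get smooth forms $\alpha^t$, $\eta^t_\pm$. Set
\[
\vartheta^0=2\sqrt t\,\alpha^t,\qquad\vartheta^\pm=\eta_\pm^t,\qquad\tilde g=(\vartheta^0)^2+(\vartheta^+)^2+(\vartheta^-)^2 .
\]

\begin{lemma}\label{L4}
The equations
\[
\sqrt t\,d\vartheta^0=0,\quad\sqrt t\,d\vartheta^\pm=\pm\tfrac12\vartheta^0\wedge\vartheta^\pm,\quad t\partial_t\vartheta^0=\tfrac12\vartheta^0,\quad t\partial_t\vartheta^\pm=0
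\]
hold up to errors whose $j$-th covariant derivatives have $\tilde g$-norm $O(t^{\beta-j/2})$, for all $j\ge0$. The coframe $\vartheta$ differs from $\vartheta_*=(2\sqrt t\,\alpha,\eta_+,\eta_-)$ by $O(t^\beta)$ in this norm.
\end{lemma}

\begin{proof}
Near an orbit segment $y=y_0$, use the coordinates $(s,y')$ with $y=y_0+\sqrt t\,y'$, and divide all coframes by $\sqrt t$. The resulting metrics are uniformly equivalent to the Euclidean one. Define a smooth comparison coframe by replacing $f$ and $\zeta_\pm$ with their first order Taylor polynomials in $y$ at $y_0$, and $\alpha'$ with $\alpha'(y_0)$. It satisfies the first equation exactly, and the second up to $O(t)$ in every $C^j$. Its coefficients have $y'$-derivatives of order at least two that are $O(t)$.

For bounded $y'$, Taylor's formula shows that the comparison coframe differs from $\vartheta_*/\sqrt t$ by $O(t^\beta)$, together with all $s$-derivatives. The usual mollifier estimates show that $(\vartheta-\vartheta_*)/\sqrt t$ is $O(t^\beta)$, together with all $s$-derivatives. They also show that the derivatives of $\vartheta/\sqrt t$ of order at least two in $y'$ are $O(t^\beta)$. Likewise $t\partial_t\alpha^t$ and $\sqrt t\,\partial_t\eta^t_\pm$ are $O(t^\beta)$ in every $C^j$. These estimates are preserved by changes of flow box and by patching. By interpolation, $\vartheta/\sqrt t$ is within $O(t^\beta)$ of the comparison coframe in every $C^j$, and the lemma follows.
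\end{proof}

Without the errors, these are the equations of the Ricci flow $4t\,ds^2+e^{2s}dy_1^2+e^{-2s}dy_2^2$ on Sol. So $\tilde g$ satisfies \eqref{hyp}. Up to $O(t^{\beta-1})$, its curvature operator is diagonal, with sectional curvatures $K_{+-}=1/(4t)$ and $K_{0\pm}=-1/(4t)$. To the same accuracy, the unit tensor
\[
\Xi=\big((\vartheta^+)^2+(\vartheta^-)^2-(\vartheta^0)^2\big)/\sqrt3
\]
satisfies
\[
2\mathring R\,\Xi=\frac\Xi t,\qquad2\mathring R\le\frac1{2t}\ \text{ on }\Xi^\perp,\qquad|\nabla\Xi|^2=\frac4{3t},\qquad D_t\Xi=0 .
\]

\subsection{Asymptotic results}
Lemma \ref{L2} would require $\beta>1$, which the regularity of the foliations does not provide. We gain what is missing from the fact that $\Xi$ is not parallel.

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1: the Ricci--DeTurck flow.} We repeat the proof of Lemma \ref{L2}, with a different argument for \eqref{C0}. Write $h=\varphi\,\Xi+h^\perp$, and let $F=|h|^2-\varepsilon\varphi^2$ for a small constant $\varepsilon>0$. Assume \eqref{boot}. In the next display we omit terms bounded by
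\[
C\big(t^{\beta/2}(|\nabla h|^2+t^{-1}|h|^2)+t^{\beta-1}|h|\big).
\]
From \eqref{box},
\begin{align*}
\Box|h|^2&\le-2|\nabla h|^2+t^{-1}\big(2\varphi^2+|h^\perp|^2\big),\\
\varphi\Box\varphi&=t^{-1}\varphi^2-2\varphi\langle\nabla h,\nabla\Xi\rangle-\varphi\langle h,\Delta\Xi\rangle .
\end{align*}
Since $|\Xi|=1$, we have $-\langle\Xi,\Delta\Xi\rangle=|\nabla\Xi|^2$ and $|\nabla\varphi|\le|\nabla h|+|\nabla\Xi||h^\perp|$. Put $q=|\nabla h|+t^{-1/2}|h^\perp|$. Up to the omitted terms, and with a universal constant $C$,
\[
-\Box\varphi^2\le-\frac{14}{3t}\varphi^2+Ct^{-1/2}|\varphi|\,q+Cq^2 .
\]
By the Cauchy--Schwarz inequality, for small $\varepsilon$ and with the same omission,
\[
\Box F\le-\tfrac32|\nabla h|^2+t^{-1}\Big(\big(2-\tfrac{14}3\varepsilon+C\varepsilon^2\big)\varphi^2+\tfrac32|h^\perp|^2\Big).
\]
Fix $\varepsilon$ so small that the coefficients of $\varphi^2$ and $|h^\perp|^2$ in the bracket are less than $2(1-\varepsilon)^2$ and $2(1-\varepsilon)$, respectively. This choice does not depend on $\beta$, and we may assume $\beta>1-\varepsilon$. Recall that $F=(1-\varepsilon)\varphi^2+|h^\perp|^2$. Restoring the omitted terms, we get for small $T$
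\[
\Box F\le2(1-\varepsilon)t^{-1}F+Ct^{\beta-1}F^{1/2}.
\]
The maximum principle gives \eqref{C0}, so the conclusion of Lemma \ref{L2} holds. Letting $\delta\to0$ along a subsequence, we obtain a Ricci--DeTurck flow $\hat g=\tilde g+h$ on $(0,T]$ with $|\nabla^jh|\le C_jt^{\beta-j/2}$.

\emph{Step 2: the diffeomorphisms.} The DeTurck field satisfies $|Y|+\sqrt t\,|\nabla Y|\le Ct^{\beta-1/2}$. In the background norm, this gives $\|Y\|_{C^1}\le Ct^{\beta-3/2}$, which is integrable at $t=0$. Let $\phi_{\delta,t}$ be the flow of $-Y$ from time $\delta$ to time $t$. As $\delta\to0$, it converges in $C^1$ to a $C^1$ diffeomorphism $\phi_{0,t}$. Put
\[
g(t)=\phi_{T,t}^*\hat g(t),\qquad\psi=\phi_{0,T}.
\]
Then $g$ is a smooth Ricci flow with $|Rm|=O(1/t)$, and $\psi^*g(t)=\phi_{0,t}^*\hat g(t)$.

At a fixed point of $M$, write $\phi_{\delta,t}^*\vartheta=(I+N)\vartheta_*$ with a matrix $N(t)$. Then $|N(\delta)|\le C\delta^\beta$. By Lemma \ref{L4} and the bound $|\mathcal L_Y\vartheta|\le Ct^{\beta-1}$,
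\[
t\partial_tN=\big[\operatorname{diag}(\tfrac12,0,0),N\big]+O(t^\beta)(I+N).
\]
The commutator has norm at most $\frac12|N|$, and $\beta>1/2$. So Gronwall's inequality gives $|N|\le Ct^\beta$, uniformly in $\delta$. Letting $\delta\to0$ and using $|h|\le Ct^\beta$ completes the proof.
\end{proof}

\begin{thebibliography}{CGS}
\bibitem[AR]{AR} L. Andersson and A. Rendall, \emph{Quiescent cosmological singularities}, Comm. Math. Phys. 218 (2001).
\bibitem[Be]{Be} T. Bell, \emph{Backward Ricci flow of compact locally homogeneous geometries on 4-manifolds}, arXiv:1507.08988.
\bibitem[CGS]{CGS} X. Cao, J. Guckenheimer and L. Saloff-Coste, \emph{The backward behavior of the Ricci and cross curvature flows on $\mathrm{SL}(2,\mathbb R)$}, arXiv:0906.4157.
\bibitem[CS]{CS} X. Cao and L. Saloff-Coste, \emph{Backward Ricci flow on locally homogeneous three-manifolds}, arXiv:0810.3352.
\bibitem[DT]{DT} D. DeTurck, \emph{Deforming metrics in the direction of their Ricci tensors}, J. Differential Geom. 18 (1983).
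\bibitem[EJ]{EJ} M. Erbar and N. Juillet, \emph{Smoothing and non-smoothing via a flow tangent to the Ricci flow}, arXiv:1603.00280.
\bibitem[FL]{FL} G. Fournodavlos and J. Luk, \emph{Asymptotically Kasner-like singularities}, Amer. J. Math. 145 (2023).
\bibitem[Gl]{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction diff\'erentiable}, Ann. Inst. Fourier 13 (1963).
\bibitem[Gr]{Gr} M. Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in Sub-Riemannian geometry, Progr. Math. 144, Birkh\"auser, 1996.
\bibitem[Ha]{Ha} R. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem[He]{He} J. Heber, \emph{Noncompact homogeneous Einstein spaces}, Invent. Math. 133 (1998).
\bibitem[HK]{HK} S. Hurder and A. Katok, \emph{Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).
\bibitem[IJ]{IJ} J. Isenberg and M. Jackson, \emph{Ricci flow of locally homogeneous geometries on closed manifolds}, J. Differential Geom. 35 (1992).
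\bibitem[Ko]{Ko} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. 22 (2014); arXiv:1206.3225.
\bibitem[La1]{La1} J. Lauret, \emph{Ricci soliton homogeneous nilmanifolds}, Math. Ann. 319 (2001).
\bibitem[La2]{La2} J. Lauret, \emph{The Ricci flow for simply connected nilmanifolds}, Comm. Anal. Geom. 19 (2011); arXiv:1004.0946.
\bibitem[Lo]{Lo} J. Lott, \emph{On the long-time behavior of type-III Ricci flow solutions}, Math. Ann. 339 (2007).
\bibitem[Ma]{Ma} J. Martinet, \emph{Formes de contact sur les vari\'et\'es de dimension 3}, Lecture Notes in Math. 209, Springer, 1971.
\bibitem[Sh]{Sh} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).
\bibitem[Si]{Si} M. Simon, \emph{Preserving curvature lower bounds when Ricci flowing non-smooth initial data}, arXiv:2411.13204.
\end{thebibliography}

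\end{document}
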